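\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{assumptions}[theorem]{Assumptions}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[The optimal H\"older exponent]{On the optimal H\"older exponent for elliptic equations in divergence form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The paper determines the best exponent in the De Giorgi--Nash--Moser theorem for the equation
\[
\diver\big(A(x)\nabla u\big)=0,\qquad A\xi\cdot\xi\ge|\xi|^2,\quad |A\xi|\le\Lambda|\xi|,
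\]
in every dimension $n\ge3$ and for every ellipticity ratio $\Lambda>1$. The matrix $A$ is real and measurable, and need not be symmetric. First, we define an exponent $\alpha$ by an explicit ordinary differential equation, and exhibit an operator with a solution that is homogeneous of degree $\alpha$. Then we prove a monotonicity formula which shows that all solutions of all such equations belong to $C^{0,\alpha}_{\mathrm{loc}}$. We also obtain the sharp Liouville theorem and the asymptotics of $\alpha$ as $\Lambda\to\infty$.

\medskip
\noindent 2020 {\em Mathematics Subject Classification.} Primary 35B65; Secondary 35B53, 35J15.
\end{abstract}

\maketitle

\section{Introduction}

Consider, in a domain $\Omega\subseteq\R^n$, the operator
\begin{equation}\label{P}
Pu:=-\diver\big(A(x)\nabla u\big),
\end{equation}
where $A$ is a real measurable matrix field such that, for some $\Lambda>1$,
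\begin{equation}\label{ell}
A(x)\xi\cdot\xi\ge|\xi|^2,\qquad |A(x)\xi|\le\Lambda|\xi|\qquad\text{for a.e. }x\in\Omega\text{ and all }\xi\in\R^n.
\end{equation}
By the theory of De Giorgi, Nash and Moser \cite{DG,Na,Mo}, weak solutions of $Pu=0$ are locally H\"older continuous, with an exponent depending only on $n$ and $\Lambda$. No symmetry of $A$ is needed for this (see \cite[Chapter~8]{GT}).

Our purpose is to find the best such exponent when $n\ge3$.

The dependence of the exponent on the ellipticity ratio is a classical problem; see \cite{Ms} for an account, and \cite{To} for its relation to Liouville theorems. For $n=2$ and symmetric $A$, Piccinini and Spagnolo \cite{PS} proved, by a monotonicity formula for the energy, that the best exponent is $\Lambda^{-1/2}$. Their estimate was refined in \cite{Ri}. For $n\ge3$ and symmetric $A$, the Harnack inequality of Bombieri and Giusti \cite{BG} gives an exponent of the form $\exp(-C\sqrt\Lambda)$. Recently, Guerra \cite{Gu} showed that the best exponent is indeed exponentially small when $n\ge3$. He constructs homogeneous solutions, first for nonsymmetric and then for symmetric coefficients. These higher-dimensional results concern the order of magnitude as $\Lambda\to\infty$. We are not aware of an earlier determination of the best exponent for the class \eqref{ell}, for any $n\ge3$ and $\Lambda>1$.

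We solve this problem for all $n\ge3$ and all $\Lambda>1$. The best exponent is the unique $\alpha>0$ for which the regular solution of
\begin{equation}\label{ode}
v''+\Big((n-2)\cot\theta-(2\alpha+n-2)\sqrt{\Lambda^2-1}\,\Big)v'+\Lambda^2\alpha(\alpha+n-2)\,v=0,\qquad v(0)=1,
\end{equation}
has its first zero at $\theta=\pi/2$. The H\"older estimate holds with the exponent $\alpha$ itself (Theorem~\ref{main}). Moreover,
\begin{equation}\label{asym}
\alpha\sim\frac{(n-2)^{n-1}}{(n-2)!}\,\Lambda^{n-2}\,e^{-\pi(n-2)\Lambda/2}\qquad\text{as }\Lambda\to\infty .
\end{equation}
The extremal matrix is the identity plus a skew-symmetric matrix. The best exponent for the subclass of symmetric matrices is a separate question, which is not settled here.

We symmetrize a solution on each sphere, using level sets and the isoperimetric inequality in the manner of Talenti \cite{Ta} and Friedland--Hayman \cite{FH}. As in \cite{PS}, the estimate then follows from a monotonicity formula. The monotone quantity, however, is not the energy. We record the flux through each superlevel set of the solution on the sphere, order the levels by the size of a weighted flux, and solve an ordinary differential equation along this ordering. The terminal value of its solution is nondecreasing in the radius.

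Here is the plan of the paper. Section~\ref{s2} fixes the notation and gives the form of \eqref{ell} that we use. In Section~\ref{s3} we define $\alpha$ and construct the extremal operator. Section~\ref{s4} contains the one-dimensional theory, and Section~\ref{s5} the monotonicity formula. In Section~\ref{s6} we prove the H\"older estimate, the Liouville theorem and \eqref{asym}. Some elementary estimates for the solution of \eqref{ode} are proved in Appendix~\ref{app}.

\section{Preliminaries and notation}\label{s2}

Let $n\ge3$ and $\Lambda>1$. The following conventions are in force.
\begin{itemize}
\item $m:=n-2$ and $k:=\sqrt{\Lambda^2-1}$. For $\alpha>0$ we put
\[
\beta:=\alpha+m,\qquad \kappa:=(\alpha+\beta)/k,\qquad \gamma_0:=\alpha/\beta .
\]
\item $s(\theta):=\sin^m\theta$. Volumes and perimeters on $\Sp^{n-1}$ are divided by $|\Sp^{n-2}|$. Thus a cap of radius $\theta$ has volume $\int_0^\theta s$ and perimeter $s(\theta)$.
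\item $B_r$ is the open ball of radius $r$ centered at the origin.
\item $C$ denotes positive constants, and $g_1\asymp g_2$ means $C^{-1}g_2\le g_1\le Cg_2$. We write $g_1\sim g_2$ if $g_1/g_2\to1$, and $g_+:=\max(g,0)$.
\end{itemize}

\begin{assumptions}\label{ass}
The operator $P$ has the form \eqref{P}, where $A:\Omega\to\R^{n\times n}$ is measurable and satisfies \eqref{ell}.
\end{assumptions}

\begin{defi}
A {\em solution} of $Pu=0$ in $\Omega$ is a function $u\in H^1_{\mathrm{loc}}(\Omega)$ such that $\int_\Omega A\nabla u\cdot\nabla\varphi\dd x=0$ for all $\varphi\in C_0^\infty(\Omega)$.
\end{defi}

\begin{lemma}\label{point}
Let $E,B\in\R^n$ satisfy $E\cdot B\ge|E|^2$ and $|B|\le\Lambda|E|$. For a unit vector $\omega$ write $E_\omega:=E\cdot\omega$, $B_\omega:=B\cdot\omega$ and $E':=E-E_\omega\omega$. Then for $p_1,p_2\in\R$ and $p_3\ge0$,
\[
E\cdot B\ge p_1B_\omega+p_2E_\omega+p_3|E'|-\tfrac14\big[(p_1+p_2)^2+(k|p_1|+p_3)^2\big].
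\]
\end{lemma}

\begin{proof}
We may assume that $E\ne0$. Write $B=\lambda E+B^\perp$ with $B^\perp\perp E$. Then $1\le\lambda\le\Lambda$, and
$|B^\perp\cdot\omega|\le|B^\perp||E'|/|E|\le\sqrt{\Lambda^2-\lambda^2}\,|E'|$. Maximizing over $E_\omega$ and $|E'|$, we see that $p_1B_\omega+p_2E_\omega+p_3|E'|-\lambda|E|^2$ is at most
\[
\frac{(\lambda p_1+p_2)^2+\big(\sqrt{\Lambda^2-\lambda^2}\,|p_1|+p_3\big)^2}{4\lambda}
=\frac{p_1p_2}2+\frac{\Lambda^2p_1^2+p_2^2+p_3^2+2|p_1|p_3\sqrt{\Lambda^2-\lambda^2}}{4\lambda}.
\]
The last expression is largest at $\lambda=1$.
\end{proof}

\section{The extremal operator}\label{s3}

This section introduces the exponent $\alpha$, the example that realizes it, and several functions of one variable attached to the example.

\subsection{The exponent}
Equation \eqref{ode} reads
\begin{equation}\label{ode2}
(pv')'+\Lambda^2\alpha\beta\,pv=0,\qquad p(\theta):=s(\theta)e^{-k(\alpha+\beta)\theta}.
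\end{equation}
The origin is a regular singular point. Let $v$ be the solution that is analytic on $[0,\pi)$ with $v(0)=1$. It satisfies $v'(0)=0$ and depends continuously on $(\alpha,k)$.

\begin{lemma}\label{expo}
There is a unique $\alpha=\alpha(n,\Lambda)>0$ for which the first zero of $v$ is $\pi/2$. It lies in $(0,1)$, and it is continuous and strictly decreasing in $\Lambda$.
\end{lemma}

\begin{proof}
Up to and including the first zero of $v$, we have $v'<0$ for $\theta>0$. Before this zero, $R:=-v'/v$ is positive and satisfies
\begin{equation}\label{ric}
R'=\Lambda^2\alpha\beta+\big(k(\alpha+\beta)-m\cot\theta\big)R+R^2,\qquad R=\frac{\Lambda^2\alpha\beta}{m+1}\,\theta+O(\theta^2).
\end{equation}
By comparison, $R$ increases strictly with $\alpha$ and with $k$. Two such solutions $R_1<R_2$ cannot blow up at the same point $\theta_0<\pi$. Indeed, we would have $R_i=(\theta_0-\theta)^{-1}+O(1)$, so that $R_2-R_1$ is bounded, whereas $(\log(R_2-R_1))'\ge R_1+R_2-C$ near $\theta_0$. Hence the first zero of $v$, which is simple, decreases strictly and continuously with $\alpha$ and $k$.

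For small $\alpha$ we have $v>0$ on $[0,\pi/2]$. For $\alpha=1$ and $k=0$ we have $v=\cos\theta$. The assertions follow.
\end{proof}

{\bf From now on $\alpha=\alpha(n,\Lambda)$.}

\subsection{A homogeneous solution}
Let $r=|x|$, let $\theta$ be the angle between $x$ and $e_n$, and let $e_r,e_\theta$ be the corresponding unit vectors.

\begin{proposition}\label{example}
The matrix $A_0:=I+k\,\sign(x_n)\,(e_\theta\otimes e_r-e_r\otimes e_\theta)$ satisfies \eqref{ell}. Let $u_0$ be odd in $x_n$ and equal to $r^\alpha e^{-k\alpha\theta}v(\theta)$ for $x_n\ge0$. Then $\diver(A_0\nabla u_0)=0$ in $\R^n$.
\end{proposition}

\begin{proof}
We have $A_0\xi\cdot\xi=|\xi|^2$ and $|A_0\xi|^2\le(1+k^2)|\xi|^2$. For $x_n>0$,
\[
A_0\nabla u_0=r^{\alpha-1}e^{-k\alpha\theta}\big[(\Lambda^2\alpha v-kv')e_r+v'e_\theta\big].
\]
The divergence of this field is $r^{\alpha-2}e^{-k\alpha\theta}$ times the left-hand side of \eqref{ode}, so it vanishes off the $x_n$-axis. By reflection the same holds for $x_n<0$, and the normal component is continuous across $\{x_n=0\}$. Since $|\nabla u_0|\le Cr^{\alpha-1}$ and $n\ge3$, the axis and the origin carry no flux, and $u_0\in H^1_{\mathrm{loc}}(\R^n)$.
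\end{proof}

\subsection{Auxiliary functions}\label{aux}
On $(0,\pi)$ let
\[
\rho(\theta):=s(\theta)e^{-\kappa|\theta-\pi/2|},\qquad q(\theta):=\int_{\pi/2}^\theta\frac{\dd\theta'}{\rho(\theta')} .
\]
The remaining functions are defined on $(0,\pi/2]$. Put
\[
\delta:=\frac\pi2-\theta,\quad c:=\frac{\rho'}{\rho}=\kappa+m\cot\theta,\quad S:=-\frac{\alpha\beta v}{v'},\quad a:=\alpha+kS,\quad b:=\beta+kS,
\]
\[
\gamma:=\frac ab,\qquad \mu:=\frac\alpha a+\frac\beta b,\qquad \Theta:=\frac{\Lambda^2}{k}(a+b)=\Lambda^2(\kappa+2S),\qquad Y_0:=\frac{\Theta S}{ab}.
\]
Then $S>0$ on $(0,\pi/2)$ and $S(\pi/2)=0$. By \eqref{ric},
\begin{equation}\label{S}
S'=mS\cot\theta-S^2-ab,\qquad \Lambda^2S=\frac{m+1}{\theta}+O(1)\quad\text{as }\theta\to0 .
\end{equation}
Define $f$ by $f'=(\Theta-c)f$ and $f(\pi/2)=1$. Then $f\asymp\theta^{m+2}$ near $0$. Finally, let
\[
w:=-fS',\qquad F:=1+\int_\theta^{\pi/2}cf=f+\int_\theta^{\pi/2}\Theta f,\qquad \tau:=\frac fF,\qquad \eta:=\frac{w}{abF}.
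\]
We have $0<\tau<1$ on $(0,\pi/2)$, and
\begin{equation}\label{tau}
\tau'/\tau=\Theta-c(1-\tau),\qquad \tau w=fab\,\eta,\qquad w+cfS=f\,(ab+S^2+\kappa S).
\end{equation}

The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{est}
On $(0,\pi/2)$ the functions $f$ and $w$ are positive and increasing, and $S$, $\gamma$, $\Theta$ are decreasing. Moreover:
\begin{enumerate}
\item[(i)] $\eta\le\alpha\beta/(ab)<1$, \ $2\eta\le\mu\le2$, \ and \ $\Theta\eta\le\Lambda^2\kappa$;
\item[(ii)] $\Theta\eta\,\delta(1+\kappa\delta)\le Y_0\le2\Lambda^2/k^2$;
\item[(iii)] $\Theta\eta\,\delta\le\mu(1-\tau)$;
\item[(iv)] $\Theta\eta\,\delta\le2(1-\eta)$;
\item[(v)] $e^{-\Theta\delta}\le\tau\le(1+\Lambda^2\kappa\delta)^{-1}$.
\end{enumerate}
\end{lemma}

\section{One-dimensional theory}\label{s4}

We now construct a functional $X$ on measures on the half-line, and prove the inequality responsible for its monotonicity. In this section $x$ denotes a real variable.

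\subsection{The functional $X$}
Let $\Pi:=\Lambda^2\rho\tau/(k(1-\tau))$. By \eqref{tau}, $(\log\Pi)'=\Theta/(1-\tau)$, and $\Pi$ increases from $0$ to $\infty$ on $(0,\pi/2)$. Define $\xi(\theta)$ by
\begin{equation}\label{xi}
(\log\xi)'=\frac{(\log\Pi)'}{1+\gamma}=\frac{\Lambda^2b}{k(1-\tau)},\qquad \xi=1\text{ where }\Pi=1 .
\end{equation}
Then $\xi$ also increases from $0$ to $\infty$. Define $N:(0,\infty)\to(0,\infty)$ by $N(\xi(\theta)):=\Pi(\theta)/\xi(\theta)$. We have $N(1)=1$, and
\[
\hat\gamma(\xi):=\xi N'(\xi)/N(\xi)\qquad\text{satisfies}\qquad\hat\gamma(\xi(\theta))=\gamma(\theta).
\]
Thus $\hat\gamma$ decreases from $\hat\gamma(0):=1$ to $\hat\gamma(\infty):=\gamma_0$.

The function $(1-\gamma)(\log\xi)'=\Lambda^2m/(k(1-\tau))$ is bounded near $\theta=0$. The function $(\gamma-\gamma_0)(\log\xi)'$ is bounded near $\pi/2$, by Lemma~\ref{est}(v). Consequently,
\begin{equation}\label{N}
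\min(\xi,\xi^{\gamma_0})\le N(\xi)\le C\xi,\qquad \xi^{-\gamma_0}N(\xi)\text{ increases to a finite limit as }\xi\to\infty .
\end{equation}

\begin{defi}
A finite measure $\nu$ on $[0,\infty)$ is {\em admissible} if it has no atoms and its support is an interval $[0,\bar\chi]$ with $\bar\chi>0$. For such $\nu$, let $x=x(\chi)$ be the continuous solution of
\begin{equation}\label{x}
\dd x=-N(\chi/x)\dd\nu(\chi),\qquad x(\bar\chi)=0,\qquad x>0\text{ on }[0,\bar\chi).
\end{equation}
We set $X(\nu):=x(0)$.
\end{defi}

To solve \eqref{x}, take $\nu([\chi,\bar\chi])$ as the independent variable and $x^{1+\gamma_0}$ as the unknown. The right-hand side becomes $(1+\gamma_0)x^{\gamma_0}N(\chi/x)$. By \eqref{N} it is bounded, continuous up to $x=0$, nonincreasing in $x$, and positive for $\chi>0$. This gives existence and uniqueness. Since $N$ is increasing and $N\le1$ on $(0,1]$, we have
\begin{equation}\label{Xb}
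\int N\big(\chi/X(\nu)\big)\dd\nu\le X(\nu)\le\bar\chi+\nu([0,\bar\chi]).
\end{equation}

The next lemma supports $X$ at $\nu$ by a linear functional. We put $x(\chi):=0$ for $\chi\ge\bar\chi$.

\begin{lemma}\label{supp}
Let $\nu$ be admissible and $X=X(\nu)$. There are positive $C^1$ functions $\Gamma,g$ on $(0,\infty)$ such that:
\begin{enumerate}
\item[(i)] $\chi\Gamma'(\chi)/\Gamma(\chi)=\hat\gamma(\chi/x(\chi))$, and $0\le\Gamma'\le\Gamma/\chi\le C/X$ with $C=C(n,\Lambda)$;
\item[(ii)] $g$ is increasing, $g(X)=1$, and $g(x)\ge x/X$ for $x\le X$;
\item[(iii)] for every admissible $\tilde\nu$,
\[
\int\Gamma\dd\tilde\nu-\int\Gamma\dd\nu\le\int_X^{X(\tilde\nu)}g(x)\dd x .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi(x)$ be the inverse of $x(\chi)$ on $(0,X)$, and let $\chi(x):=0$ for $x\ge X$. Define $g$ by $xg'/g=\hat\gamma(\chi(x)/x)$ and $g(X)=1$. This gives (ii).

Define $\Gamma$, up to a constant factor, by the identity in (i). Along the graph $x=x(\chi)$, $0<\chi<\bar\chi$, the quotient $\Gamma(\chi)/(g(x)N(\chi/x))$ is constant. We choose the factor so that it equals $1$.

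For fixed $x<X$, the derivative of $\log(N(\chi/x)/\Gamma(\chi))$ with respect to $\log\chi$ is $\hat\gamma(\chi/x)-\hat\gamma(\chi/x(\chi))$. It is nonpositive for $\chi<\chi(x)$ and nonnegative for $\chi>\chi(x)$. For $x\ge X$ we have $g=x/X$, so $g(x)N(\chi/x)$ is nondecreasing in $x$. Hence
\[
\Gamma(\chi)\le g(x)N(\chi/x)\qquad\text{for all }\chi,x>0 .
\]
Taking $x=X$ and using \eqref{N}, we complete the proof of (i). Taking for $x$ the solution of \eqref{x} associated with $\tilde\nu$, we obtain $\int\Gamma\dd\tilde\nu\le\int_0^{X(\tilde\nu)}g$, with equality when $\tilde\nu=\nu$. This proves (iii).
\end{proof}

\subsection{An algebraic lemma}
Consider the convex function
\[
\Phi(Y,M):=Y-M+\frac{k^2(M-Y)^2+M^2}{4\Lambda^2}.
\]
In the following lemma the auxiliary functions are evaluated at a fixed point of $(0,\pi/2)$.

\begin{lemma}\label{alg}
Let $z\le\delta$ and $J:=\Theta\delta+2\tau$. Put
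\[
(\pi_1,\pi_2,\pi_3):=
\begin{cases}
(-\Theta\eta z,\,-\Theta\eta z,\,0)&\text{if }z\ge-\delta,\\
(\eta(J-2),\,\eta J,\,\eta)&\text{if }z<-\delta,
\end{cases}
\qquad M:=\pi_2 .
\]
Then $M\le\mu$, and there is $Y\ge-Y_0$ such that
\[
Y(1-cz)\ge\pi_1,\qquad \Phi(Y,M)\le-\pi_3 .
\]
\end{lemma}

\begin{proof}
Items (i)--(v) below refer to Lemma~\ref{est}. By (iii) and (i),
\[
M\le\eta J\le\mu(1-\tau)+2\eta\tau\le\mu .
\]
We shall use the following fact:
\begin{equation}\label{fact}
\Phi\Big(\frac{M_1}{1+\sigma},M_1\Big)\le0\qquad\text{if }\sigma>0\text{ and }0\le M_1\le2\min(1,\Lambda^2\sigma).
\end{equation}
Indeed, $d:=M_1\sigma/(1+\sigma)$ satisfies $k^2d^2+M_1^2\le d(\Lambda^2M_1+M_1/\sigma)\le4\Lambda^2d$. Recall also that $c\ge\kappa$.

{\bf Case 1:} $0\le z\le\delta$. Take $Y:=-\Theta\eta z(1+\kappa z)$. Then $Y\ge-Y_0$ by (ii), and $Y(1-cz)\ge\pi_1$ because $(1+\kappa z)(1-cz)\le1$. Let $d:=M-Y=\Theta\eta\kappa z^2$. By (i), $M^2\le\Lambda^2d$. By (ii), $k^2d\le2\Lambda^2$. Hence $\Phi(Y,M)\le-d/4\le0$.

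{\bf Case 2:} $-\delta\le z<0$. Take $Y:=M/(1+\kappa|z|)$. Then $Y(1-cz)\ge\pi_1$. We have $M\le2$, and $M\le\Lambda^2\kappa|z|$ by (i). So \eqref{fact} applies with $\sigma=\kappa|z|$.

{\bf Case 3:} $z<-\delta$ and $J\ge2$. Take $Y:=\eta(J-2)/(1+\kappa\delta)$. Then $Y(1-cz)\ge\pi_1$, and
\[
(Y,M)=\eta\,(0,2)+(1-\eta)\Big(\frac{M_1}{1+\kappa\delta},M_1\Big),\qquad M_1:=\frac{\eta(J-2)}{1-\eta}.
\]
Since $\Phi$ is convex and $\Phi(0,2)=-1$, it suffices by \eqref{fact} to show that $M_1\le2\min(1,l)$, where $l:=\Lambda^2\kappa\delta$. As $J-2\le\Theta\delta$, (iv) gives $M_1\le2$. If $l<1$, then (v) gives $2(1-\tau)\ge2l/(1+l)\ge l$. Together with (i), this yields
\[
J-2\le\Theta\delta-l=\frac{2kS}{\alpha+\beta}\,l,\qquad \frac{\eta}{1-\eta}\le\frac{\alpha\beta}{ab-\alpha\beta}\le\frac{\alpha\beta}{kS(\alpha+\beta)} .
\]
Hence $M_1\le l/2$.

{\bf Case 4:} $z<-\delta$ and $J<2$. Take $Y:=0$, so that $Y(1-cz)\ge\pi_1$. The inequality $\Phi(0,\eta J)\le-\eta$ is equivalent to $(2-J)^2\le(1-\eta)J^2$. Put $j:=\Theta\delta<2$. By (v),
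\[
J\ge j+2e^{-j}\ge\max(2-j,\,1+\log2).
\]
Thus $(2-J)^2\le j/3$ and $J^2\ge2$. By (iv), $1-\eta\ge j/(2+j)\ge j/4$, and the inequality follows.
\end{proof}

\subsection{The main inequality}
\begin{defi}
A {\em profile} is a pair $(\chi,\theta)$ of absolutely continuous functions on a compact interval $I$ such that $\theta$ decreases strictly from $\pi$ to $0$, $0\le\chi\le C\sin^{m+1}\theta$ for some $C$, and $\chi>0$, $\chi'\ne0$ a.e. Its {\em measure} $\nu$ is given by
\[
\int\varphi\dd\nu:=\frac12\int_I\varphi(\chi(y))\,e^{\alpha|\theta(y)-\pi/2|/k}\dd y .
\]
\end{defi}

Every level set of $\chi$ is null, so $\nu$ is admissible, with $\bar\chi=\max\chi$.

\begin{proposition}\label{oned}
Let $(\chi,\theta)$ be a profile, and let $\Gamma$ be associated with its measure by Lemma~\ref{supp}. Write
\[
\tilde\gamma:=\frac{\chi\Gamma'(\chi)}{\Gamma(\chi)},\qquad \varepsilon:=\frac{\beta-\alpha/\tilde\gamma}{k},\qquad
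W:=\frac{(\lambda_1-\varepsilon)^2+(k\lambda_1+\lambda_2)^2}{4}+\frac{\beta\lambda_1}{k}.
\]
Suppose that $D\in L^1(I)$ satisfies, for a.e.\ $y\in I$ and all $\lambda_1,\lambda_2\ge0$,
\begin{equation}\label{D}
D\ge\frac{\tilde\gamma\,\chi\Gamma(\chi)}{\rho(\theta)}\Big(\lambda_1\frac{|\chi'|}{\chi}-W|\theta'|\Big)+(\tilde\gamma\lambda_2-\tilde\gamma\beta-\alpha)\,\Gamma(\chi)\,e^{\alpha|\theta-\pi/2|/k}.
\end{equation}
Then $\int_ID\dd y\ge0$.
\end{proposition}

\begin{proof}
We bound $D\dd y$ from below, after rearrangement, by an exact differential.

{\bf Step 1: Functions of the level.} For a level $\chi\in(0,\bar\chi)$ define $\vartheta(\chi)\in(0,\pi/2)$ by $\xi(\vartheta)=\chi/x(\chi)$, and let
\[
Q(\chi):=-\frac12\int_{\{y\,:\,\chi(y)>\chi\}}\frac{|\theta'|}{\rho(\theta)}\dd y .
\]
Both functions are continuous and nondecreasing. In the rest of the proof, the functions of Subsection~\ref{aux} are evaluated at $\vartheta(\chi)$ unless another argument is shown. In particular, $\tilde\gamma=\gamma=a/b$ and $\varepsilon=mS/a$. Set
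\[
z:=\rho\,(Q-q),\qquad T:=1-cz,\qquad K:=\frac{\chi\Gamma}{f\rho}.
\]
Since $Q\le0$ and $\rho$ increases on $(0,\pi/2)$, we have $z\le-\rho q\le\delta$. Introduce the nonnegative measures
\[
\dd\ell_1:=\frac{k}{\Lambda^2b}\,\frac{\dd\chi}{\chi},\qquad \dd\ell_2:=\frac{\rho}{b\chi}\dd\nu,\qquad \dd\ell_3:=\rho\dd Q .
\]
By \eqref{x}, $\dd\log\xi=\dd\chi/\chi+\Pi\dd\nu/\chi$. Using \eqref{xi}, the identity $(\log(f\rho))'=\Theta$, and the chain rule for continuous functions of locally bounded variation, we get
\begin{equation}\label{diffs}
\dd\vartheta=(1-\tau)\dd\ell_1+\tau\dd\ell_2,\qquad \dd\log K=\Theta(\dd\ell_1-\dd\vartheta),\qquad \dd z=\dd\ell_3-T\dd\vartheta .
\end{equation}

{\bf Step 2: Rearrangement.} As a function of $q\in\R$, the weight $1/\rho$ is even. It is also convex, since its derivative for $q<0$ is $-c$, which is negative and increasing. In the variable $q$, the set $\{\chi(y)>\chi\}$ is bounded and has measure $2|Q|$. Its two extreme points therefore lie at distance at least $2|Q|$ from each other. By convexity, the sum of the weights at these points is at least twice the weight at $q=Q$. Estimating the latter by the tangent line at $q(\vartheta)$, we obtain
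\begin{equation}\label{iso}
\sum_{\{y\,:\,\chi(y)=\chi\}}\frac1{\rho(\theta(y))}\ge2\Big(\frac1\rho-c\,(Q-q)\Big)=\frac{2T}{\rho}.
\end{equation}

Let $Y,M$ be chosen as in the proof of Lemma~\ref{alg}. They are locally bounded Borel functions of the level. In \eqref{D} take
\[
\lambda_1:=\frac{kb}{\Lambda^2}(Y_0+Y)\ge0,\qquad \lambda_2:=b(\mu-M)\ge0 .
\]
Then
\[
\lambda_1-\varepsilon=2S+\frac{kbY}{\Lambda^2},\qquad k\lambda_1+\lambda_2=b\Big(2+\frac{k^2Y}{\Lambda^2}-M\Big),\qquad \gamma\lambda_2-\gamma\beta-\alpha=-aM .
\]
Expanding the squares and using \eqref{tau}, we find
\[
\gamma W=ab+S^2+\kappa S+ab\,\Phi(Y,M)=ab\,\big(W_0+\Phi(Y,M)\big),\qquad W_0:=\frac{w+cfS}{fab}.
\]
Integrate \eqref{D} over $\{\chi_1<\chi(y)<\chi_2\}$, where $0<\chi_1<\chi_2<\bar\chi$. We apply the area formula and \eqref{iso} to the term with $|\chi'|$, and then use Lemma~\ref{alg}. The result is
\begin{equation}\label{low}
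\frac12\int_{\{\chi_1<\chi<\chi_2\}}D\dd y\ge\int_{\chi_1}^{\chi_2}Kfab\,\big[(Y_0T+\pi_1)\dd\ell_1-\pi_2\dd\ell_2-(W_0-\pi_3)\dd\ell_3\big].
\end{equation}

{\bf Step 3: A primitive.} Put $\sigma:=-z-\delta$ and
\[
H:=K\big(fST-wz-\tau w\,\sigma_+\big).
\]
We claim that the integrand on the right of \eqref{low} is at least $\dd H$.

We have $(fS)'=(\Theta-c)fS-w$ and $w'=-c'fS$ (see \eqref{w}). Hence \eqref{diffs} gives
\[
\dd(fST-wz)=\Theta fST\dd\vartheta-(w+cfS)\dd\ell_3 .
\]
Since $\dd\ell_1-\dd\vartheta=\tau(\dd\ell_1-\dd\ell_2)$, it follows that
\begin{equation}\label{dH1}
\dd\big(K(fST-wz)\big)=Kfab\,\big[Y_0T\dd\ell_1-\Theta\eta z\,(\dd\ell_1-\dd\ell_2)-W_0\dd\ell_3\big].
\end{equation}
This proves the claim on the set $\{\sigma\le0\}$, where $\sigma_+$ and $\dd\sigma_+$ vanish.

On $\{\sigma>0\}$ we have $\dd\sigma=(T+1)\dd\vartheta-\dd\ell_3$ and $T+1-c\sigma=2+c\delta\ge2$. By \eqref{tau}, \eqref{diffs} and $w'\ge0$, we also have $\dd\log(K\tau w)\ge\Theta\dd\ell_1-c\dd\vartheta$. Therefore
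\[
\dd(K\tau w\sigma)\ge Kfab\,\eta\,\big[\Theta\sigma\dd\ell_1+2(1-\tau)\dd\ell_1+2\tau\dd\ell_2-\dd\ell_3\big].
\]
Subtracting this from \eqref{dH1}, we get
\[
\dd H\le Kfab\,\big[(Y_0T+\eta(J-2))\dd\ell_1-\eta(\Theta|z|+2\tau)\dd\ell_2-(W_0-\eta)\dd\ell_3\big].
\]
As $|z|>\delta$, the claim follows. Thus the right-hand side of \eqref{low} is at least $H(\chi_2)-H(\chi_1)$.

{\bf Step 4: Boundary values.} As $\chi\to\bar\chi$, we have $\vartheta\to\pi/2$ and $Q\to0$. So $S\to0$ and $z\to0$, while $K$ stays bounded. Hence $H\to0$.

As $\chi\to0$, we have $x(\chi)\to X(\nu)$, and \eqref{xi} and \eqref{S} give $\chi\asymp\vartheta^{m+1}$. Since $\chi\Gamma\le C\chi^2$ and $f\rho\asymp\vartheta^{2m+2}$, the function $K$ is bounded. On $\{\chi(y)>\chi\}$ we have $\sin\theta\ge\vartheta/C$, so $|Q|+|q|\le C\vartheta^{-m}$ and $z$ is bounded. Finally, $fS$, $cfS$ and $w$ are $O(\vartheta^m)$. Hence $H\to0$ here as well.

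Letting $\chi_1\to0$ and $\chi_2\to\bar\chi$ in \eqref{low} completes the proof.
\end{proof}

\section{The monotonicity formula}\label{s5}

We apply the one-dimensional theory to the restrictions of a solution to spheres.

{\bf In this section Assumptions~\ref{ass} hold in $B_1$, the matrix $A$ is real analytic, and $u$ is a nonconstant solution of $Pu=0$ in $B_1$.}

Then $u$ is real analytic \cite{Mor}. It is nonconstant on each sphere $\partial B_r$, by the maximum principle and analyticity. Its critical set on each such sphere is therefore null.

\subsection{Level sets}
For $r=e^t<1$ and $\omega\in\Sp^{n-1}$ set
\[
U(t,\omega):=r^{-\alpha}u(r\omega),\qquad E:=r^{1-\alpha}\nabla u(r\omega),\qquad B:=A(r\omega)E .
\]
In the notation of Lemma~\ref{point}, $E_\omega=U_t+\alpha U$ and $E'=\nabla_\omega U$. The equation becomes
$\partial_tB_\omega+\beta B_\omega+\diver_\omega(B-B_\omega\omega)=0$. For $y\in\R$ let
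\[
V(t,y):=|\{U(t,\cdot)>y\}|=:\int_0^{\theta(t,y)}s,\qquad \Psi(t,y):=\int_{\{U(t,\cdot)>y\}}B_\omega .
\]
Let $I_t$ be the range of $U(t,\cdot)$. The total flux through a sphere is zero, so
\begin{equation}\label{tri}
|\Psi|\le C\min\big(V,|\Sp^{n-1}|-V\big),
\end{equation}
locally uniformly in $t$. For a regular value $l$ of $u$, the divergence theorem gives
\begin{equation}\label{flux}
|\Sp^{n-2}|\,r^\beta\,\Psi(t,r^{-\alpha}l)=\int_{B_r\cap\{u=l\}}\frac{A\nabla u\cdot\nabla u}{|\nabla u|}.
\end{equation}
Hence $\Psi\ge0$, and $\Psi(t,\cdot)>0$ a.e.\ in $I_t$.

Write $[G](y):=\int_{\{U=y\}}G/|\nabla_\omega U|$. By the coarea formula, $[G]$ is the density of the image of $G\dd\omega$ under $U(t,\cdot)$. So $V$ and $\Psi$ are absolutely continuous in $y$, with $V_y=-[1]$ and $\Psi_y=-[B_\omega]$.

For $\varphi\in C_0^\infty(\R)$ let $\varphi_1(y):=\int_{-\infty}^y\varphi$. Then $\int V\varphi\dd y=\int\varphi_1(U)\dd\omega$ and $\int\Psi\varphi\dd y=\int B_\omega\varphi_1(U)\dd\omega$. Differentiating in $t$ and using the equation, we obtain
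\begin{equation}\label{evol}
V_t=\alpha yV_y+[E_\omega],\qquad \Psi_t=\alpha y\Psi_y+[E\cdot B]-\beta\Psi .
\end{equation}
The right-hand sides are bounded in $L^1(\dd y)$, locally in $t$. Thus $t\mapsto(\Psi,V)$ is locally Lipschitz with values in $L^1_{\mathrm{loc}}(\dd y)$. Being an indefinite Bochner integral, it is differentiable in that space for a.e.\ $t$.

Define
\[
\chi(t,y):=\Psi(t,y)\,e^{-\beta|\theta(t,y)-\pi/2|/k}.
\]

\begin{defi}
We call $\Lambda$ {\em nonexceptional for $u$} if $\chi_y\ne0$ for a.e.\ $(t,y)$ with $y\in I_t$.
\end{defi}

\begin{rem}\label{gen}
For fixed $A$ and $u$, only countably many $\Lambda$ are exceptional. Indeed, $\chi_y=0$ means that the ratio of $\partial_y\log\Psi$ to $\partial_y|\theta-\pi/2|$ equals $\beta/k$. As a function of $r$ and of the level $l=r^\alpha y$, this ratio is defined a.e.\ and does not depend on $\Lambda$. It takes only countably many values on sets of positive measure, and $\beta/k$ is strictly decreasing in $\Lambda$.
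\end{rem}

If $\Lambda$ is nonexceptional, then $(\chi(t,\cdot),\theta(t,\cdot))$ is a profile on $I_t$ for all $t$ in a set $\mathcal G\subset(-\infty,0)$ of full measure. We denote its measure by $\nu_t$, and put $X(t):=X(\nu_t)$.

\subsection{Monotonicity}
\begin{theorem}\label{mono}
If $\Lambda$ is nonexceptional for $u$, then $X$ is nondecreasing on $\mathcal G$.
\end{theorem}

\begin{proof}
We work on a compact interval of values of $t$. Fix $t_0\in\mathcal G$, and let $\Gamma,g$ be associated with $\nu_{t_0}$ by Lemma~\ref{supp}, with $\Gamma(0):=0$. Then
\[
\int\Gamma\dd\nu_t=\frac12\int\mathcal N(\Psi,V)\dd y=:\mathcal J(t),\qquad
\mathcal N:=e^{\alpha|\theta-\pi/2|/k}\,\Gamma\big(\Psi e^{-\beta|\theta-\pi/2|/k}\big).
\]
Let $\iota:=\sign(\pi/2-\theta)$ and $s=s(\theta)$. In the notation of Proposition~\ref{oned},
\[
\mathcal N_\Psi=\frac{\tilde\gamma\mathcal N}{\Psi},\qquad \mathcal N_V=\frac{\iota\,\varepsilon\tilde\gamma\mathcal N}{s},\qquad 0\le\varepsilon\le\frac\beta k .
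\]
By Lemma~\ref{supp}(i), $\mathcal N$ is Lipschitz, with constant $C/X(t_0)$, on the triangle given by $\Psi\ge0$ and \eqref{tri}. Hence $|\mathcal J(t)-\mathcal J(t_0)|\le C|t-t_0|/X(t_0)$, with $C$ independent of $t_0$.

If $t\in\mathcal G$ and $X(t)<X(t_0)$, then Lemma~\ref{supp}(ii),(iii) give $X(t_0)^2-X(t)^2\le C|t-t_0|$. Since $t$ and $t_0$ may be interchanged, $X^2$ extends to a locally Lipschitz function. By Lemma~\ref{supp}(iii), it now suffices to show that $\mathcal J'(t_0)\ge0$ whenever $(\Psi,V)$ is differentiable in $L^1_{\mathrm{loc}}$ at $t_0$.

At such a point, $\mathcal N$ is differentiable at $(\Psi,V)(t_0,y)$ for a.e.\ $y\in I_{t_0}$, and $\Psi_t=V_t=0$ outside $I_{t_0}$. The chain rule, \eqref{evol} and an integration by parts give $2\mathcal J'(t_0)=\int_{I_{t_0}}D\dd y$, where
\[
D:=\frac{\tilde\gamma\mathcal N}{\Psi}\Big([E\cdot B]+\iota\varepsilon\frac\Psi s[E_\omega]\Big)-(\tilde\gamma\beta+\alpha)\mathcal N\in L^1(I_{t_0}).
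\]
It remains to verify \eqref{D}.

Fix a regular value $y$ of $U(t_0,\cdot)$ with $\Psi>0$, $\chi_y\ne0$ and $\theta\ne\pi/2$. Let $\lambda_1,\lambda_2\ge0$ and $\iota_1:=-\sign\chi_y$. Apply Lemma~\ref{point} on $\{U=y\}$ with
\[
(p_1,p_2,p_3)=\frac\Psi s\,(\iota_1\lambda_1,\,-\iota\varepsilon,\,\lambda_2).
\]
We have
\[
[1]=s|\theta_y|,\qquad [B_\omega]=-\Psi\Big(\frac{\chi_y}{\chi}+\frac{\iota\beta}{k}|\theta_y|\Big),\qquad \big[|E'|\big]\ge s ,
\]
the last by the isoperimetric inequality on the sphere. Therefore
\[
[E\cdot B]+\iota\varepsilon\frac\Psi s[E_\omega]\ge\lambda_2\Psi+\frac{\Psi^2}{s}\Big(\lambda_1\frac{|\chi_y|}{\chi}-W_{\iota\iota_1}|\theta_y|\Big),
\]
where
\[
W_\pm:=\frac{(\lambda_1\mp\varepsilon)^2+(k\lambda_1+\lambda_2)^2}4\pm\frac{\beta\lambda_1}{k}.
\]
Now $W_+=W$ and $W_+-W_-=\lambda_1(2\beta/k-\varepsilon)\ge0$. Moreover, $\mathcal N\Psi/s=\chi\Gamma(\chi)/\rho(\theta)$. So \eqref{D} holds, and Proposition~\ref{oned} yields $\mathcal J'(t_0)\ge0$.
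\end{proof}

\section{H\"older continuity and the Liouville theorem}\label{s6}

In this section we return to measurable coefficients and prove the main results.

\subsection{The optimal exponent}
\begin{theorem}\label{main}
Let $n\ge3$ and $\Lambda>1$, and let $\alpha=\alpha(n,\Lambda)$ be given by Lemma~\ref{expo}.
\begin{enumerate}
\item[(i)] Let Assumptions~\ref{ass} hold in $B_2$, and let $u\in L^2(B_2)$ be a solution of $Pu=0$ in $B_2$. Then
\[
|u(x)-u(x')|\le C(n,\Lambda)\,|x-x'|^\alpha\,\|u\|_{L^2(B_2)}\qquad\text{for all }x,x'\in B_1 .
\]
\item[(ii)] There are a matrix satisfying \eqref{ell} in $\R^n$ and a solution which is not H\"older continuous at the origin with any exponent larger than $\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (ii) follows from Proposition~\ref{example}. For (i), by Morrey's Dirichlet growth theorem \cite[Theorem~7.19]{GT}, Caccioppoli's inequality and scaling, it suffices to prove that every solution $u\in H^1(B_1)$ satisfies
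\begin{equation}\label{morrey}
\int_{B_r}|\nabla u|^2\le C(n,\Lambda)\,r^{n-2+2\alpha}\int_{B_1}|\nabla u|^2\qquad\text{for }0<r<1 .
\end{equation}

{\bf Step 1.} Assume that $A$ is analytic, that $\int_{B_1}|\nabla u|^2=1$, and that $\Lambda$ is nonexceptional for $u$. In this step the constants depend only on $n$ and $\Lambda$, and are locally bounded in $\Lambda\in(1,\infty)$. By \eqref{flux} and the coarea formula,
\[
\mathcal E(t):=r^{-(n-2+2\alpha)}\int_{B_r}|\nabla u|^2\asymp\int\Psi\dd y\asymp\int\chi\dd\nu_t\qquad(t\in\mathcal G).
\]
Since $u$ is smooth and $\alpha<1$, the number $\mathcal E^*:=\sup_{t<0}\mathcal E(t)$ is finite. Also $\mathcal E^*\ge1$.

The right-hand side of \eqref{flux} is nondecreasing in $r$. Averaging over radii in $(r,2r)$, we get for $r\le1/2$
\begin{equation}\label{top}
\bar\chi(t):=\max_y\chi(t,y)\le Cr^{-\beta-1}\int_{B_{2r}}|\nabla u|\le C\sqrt{\mathcal E^*}.
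\end{equation}
Choose $t_0\in\mathcal G$ with $1/4<e^{t_0}<1/2$. The first inequality in \eqref{top} gives $\bar\chi(t_0)\le C$. By local boundedness \cite[Theorem~8.17]{GT} and Poincar\'e's inequality, $|I_{t_0}|\le C$, so $\nu_{t_0}$ has mass at most $C$. Hence \eqref{Xb} and Theorem~\ref{mono} give
\[
X(t)\le X(t_0)\le C\qquad\text{for }t\in\mathcal G,\ t\le t_0 .
\]
By \eqref{N}, $N(\xi)\ge\xi(1+\xi)^{\gamma_0-1}$. For these $t$, the lower bound in \eqref{Xb} and \eqref{top} now yield
\[
\mathcal E(t)\le C\int\chi\dd\nu_t\le CX(t)^{1+\gamma_0}\big(X(t)+\bar\chi(t)\big)^{1-\gamma_0}\le C(\mathcal E^*)^{1/2}.
\]
For $t\ge t_0$ we have $\mathcal E(t)\le C$. As $\mathcal E$ is continuous, $\mathcal E^*\le C(\mathcal E^*)^{1/2}$. This proves \eqref{morrey}.

{\bf Step 2.} If $A$ is analytic and $\Lambda$ is exceptional, apply Step~1 with nonexceptional values $\Lambda_j\downarrow\Lambda$. They exist by Remark~\ref{gen}, and $\alpha(n,\Lambda_j)\to\alpha$ by Lemma~\ref{expo}.

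{\bf Step 3.} For measurable $A$, extend $A$ by the identity outside $B_1$ and convolve it with Gaussians. Since the conditions \eqref{ell} are convex, we obtain analytic matrices $A_j$ that satisfy \eqref{ell} and converge to $A$ a.e. Let $u_j\in u+H^1_0(B_1)$ solve $\diver(A_j\nabla u_j)=0$. Then
\[
\|\nabla(u_j-u)\|_{L^2(B_1)}\le\|(A_j-A)\nabla u\|_{L^2(B_1)}\to0,
\]
and \eqref{morrey} passes to the limit.
\end{proof}

Applying Theorem~\ref{main}(i) to $u(Rx)$ and letting $R\to\infty$, we obtain the sharp Liouville theorem.

\begin{cor}
Let Assumptions~\ref{ass} hold in $\R^n$. Every solution of $Pu=0$ in $\R^n$ with $u(x)=o(|x|^\alpha)$ as $|x|\to\infty$ is constant. The condition $o(|x|^\alpha)$ cannot be replaced by $O(|x|^\alpha)$.
\end{cor}

\begin{rem}
(1) The matrix $A_0$ is the identity plus a skew-symmetric matrix of norm $k$. So $\alpha$ is also the best exponent for the equations $\Delta u+\diver(Z\nabla u)=0$ with $Z^T=-Z$ and operator norm $\|Z\|\le k$.

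(2) The theorem applies to every $u\in H^1_{\mathrm{loc}}$ for which there is a divergence-free field $B$ with $B\cdot\nabla u\ge|\nabla u|^2$ and $|B|\le\Lambda|\nabla u|$. In particular, it covers quasilinear equations with these structure conditions. Indeed, write $E=\nabla u$ and $B=\lambda E+B^\perp$ as in Lemma~\ref{point}. Take $A:=\lambda I+(B^\perp\otimes E-E\otimes B^\perp)/|E|^2$ where $E\ne0$, and $A:=I$ elsewhere.
\end{rem}

\subsection{Large ellipticity ratio}
\begin{proposition}
For fixed $n\ge3$, formula \eqref{asym} holds as $\Lambda\to\infty$.
\end{proposition}

\begin{proof}
Let $h:=k(\alpha+\beta)\ge km$ and $\lambda:=\Lambda^2\alpha\beta$. By \eqref{ode2},
\[
v(\theta)=\lambda\int_\theta^{\pi/2}\frac1{p(\theta')}\Big(\int_0^{\theta'}pv\Big)\dd\theta',\qquad p=e^{-h\theta}\sin^m\theta .
\]
Since $v$ is decreasing, taking $\theta=\pi/4$ and $\theta=0$ gives
\[
\int_0^{\pi/4}p\int_{\pi/4}^{\pi/2}\frac1p\le\frac1\lambda\le\int_0^{\pi/2}\frac1{p(\theta)}\Big(\int_0^\theta p\Big)\dd\theta .
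\]
By Laplace's method, both sides are asymptotic to $m!\,h^{-m-2}e^{\pi h/2}$ as $h\to\infty$. In particular, $\alpha$ is exponentially small in $\Lambda$, and so $h=m\Lambda+o(1)$. Hence $m\Lambda^2\alpha\sim(m\Lambda)^{m+2}e^{-\pi m\Lambda/2}/m!$, which is \eqref{asym}.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{est}}\label{app}

All integrals below are taken over $(\theta,\pi/2)$.

{\bf Step 1: Monotonicity.} Differentiating \eqref{S} gives $S''=c'S-(\Theta-c)S'$. Hence
\begin{equation}\label{w}
w'=-c'fS>0 .
\end{equation}
Since $w=O(\theta^m)$ near $0$ and $w(\pi/2)=\alpha\beta$, we have $0<w\le\alpha\beta$. So $S$ is decreasing, and so are $\gamma$ and $\Theta$.

Put $\zeta:=\Lambda^2S+k(\alpha+\beta)-m\cot\theta$. Then
\begin{equation}\label{zeta}
S'=-\alpha\beta-S\zeta,\qquad f'/f=\Lambda^2S+\zeta,\qquad (fS)'=f(\Lambda^2S^2-\alpha\beta).
\end{equation}
Let $\psi>0$ solve $\psi'=\Lambda^2S\psi$, so that $\psi\asymp\theta^{m+1}$. Then
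\[
(\psi\zeta)'=\psi\,\big(m/\sin^2\theta-\Lambda^2\alpha\beta\big).
\]
Thus $\psi\zeta$ first increases and then, possibly, decreases. It tends to $0$ at $0$ and is positive at $\pi/2$. Therefore $\zeta>0$, and $f$ is increasing. In particular, $f\le1\le F$.

{\bf Step 2: Proof of (i) and (ii).} From $w\le\alpha\beta$ and $F\ge1$ we get $\eta\le\alpha\beta/(ab)$. The rest of (i) follows from $\alpha<a$ and $\beta<b$. Next,
\begin{equation}\label{Sw}
S=\int\frac wf\ge w\int\frac1f\ge w\delta,\qquad F\ge1+\kappa\int f .
\end{equation}
By the Cauchy--Schwarz inequality, $SF\ge w(\delta+\kappa\delta^2)$. This is the first inequality in (ii). The second holds because $k^2Y_0=\Lambda^2kS(1/a+1/b)\le2\Lambda^2$.

{\bf Step 3: Proof of (iii).} By \eqref{zeta},
\[
f(\alpha b+\beta a)-w=-(fS)'+mfS\cot\theta .
\]
Since $w$ is increasing and $S(\pi/2)=0$, integration gives
\begin{equation}\label{wd}
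w\delta\le\int w\le\int f(\alpha b+\beta a).
\end{equation}
The quotient $(\alpha b+\beta a)/(a+b)=(\alpha+\beta\gamma)/(1+\gamma)$ is decreasing in $\theta$. Hence
\[
\Theta w\delta\le(\alpha b+\beta a)\int\Theta f=(\alpha b+\beta a)(F-f).
\]
Dividing by $abF$, we obtain (iii).

{\bf Step 4: Proof of (iv).} Write $\Theta=k(a+b)+(a+b)/k$. By \eqref{Sw},
\[
k(a+b)w\delta\le kS(a+b)\le2(ab-\alpha\beta).
\]
We also have $(a+b)(\alpha b+\beta a)=2(\alpha+\beta)ab-m^2kS$. So \eqref{wd} and \eqref{Sw} give
\[
\frac{a+b}{k}\,w\delta\le\frac{(a+b)(\alpha b+\beta a)}{k}\int f\le2ab\,\kappa\int f\le2ab(F-1).
\]
Adding the two bounds, $\Theta w\delta\le2(abF-\alpha\beta)\le2(abF-w)$. This is (iv).

{\bf Step 5: Proof of (v).} By \eqref{tau} and $\tau(\pi/2)=1$, we have $\log(1/\tau)\le\int\Theta\le\Theta\delta$. Since $f$ is increasing and $\Theta\ge\Lambda^2\kappa$,
\[
\frac1\tau=1+\frac1f\int\Theta f\ge1+\Lambda^2\kappa\delta .
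\]
This completes the proof. \qed

\end{document}
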